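\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\Id}{\mathbf{I}}
\newcommand{\Od}{\mathrm{O}(d)}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\MI}{MI}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\br}{br}

\begin{document}
\title{\bf Exact Thresholds for Angular and Orthogonal Group\\ Synchronization on Sparse Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Group synchronization estimates group elements from noisy ratios observed on the edges of a network. We consider an Erd\H{o}s--R\'enyi network of bounded average degree $\Delta$, with Gaussian or Langevin noise, and find the exact noise level at which estimation becomes possible. Let $\eta$ be the fraction of the variance of a ratio that is explained by its own measurement. If $\Delta\eta>1$, a polynomial-time variant of the power method beats random guessing. If $\Delta\eta\le1$, we prove that no method does. This holds for angular and quaternion synchronization at every degree, and for $\Od$ synchronization in every dimension once $\Delta\ge C_0d^6$. For $\Od$ in this range, the efficient estimator also attains the optimal correlation up to an absolute constant at every noise level. The answer depends on the group: for $\SO(3)$ and for permutations, estimation is possible strictly below $\Delta\eta=1$ at large degree. Our argument also determines the reconstruction threshold of the XY and Heisenberg models on every tree.
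\end{abstract}

\section{Introduction}
Let $G_1,\dots,G_n$ be unknown elements of a compact matrix group $\GG$. For every edge $ij$ of a network we observe
\[
Y_{ij}=\text{a noisy copy of }G_iG_j^\top ,
\]
and we wish to estimate the $G_i$ up to a common right factor. We treat three families of groups.

\paragraph{Angular and quaternion synchronization:} $\GG=\SO(2)$ is the problem of recovering angles from their offsets \cite{S11}. Its non-commutative analogue is the group $\SU(2)$ of unit quaternions, which we let act on $\RR^4$ by left multiplication.

\paragraph{Orthogonal group synchronization:} $\GG=\Od$ is the standard model for aligning frames in $\RR^d$. For $d=1$ it is the problem of recovering signs.

\paragraph{Rotation and permutation synchronization:} $\GG=\SO(3)$ arises in robotics \cite{RCBL19}, and permutation groups arise in multi-way matching.

\medskip
Ling \cite{L20} proved near-optimal block-wise bounds for spectral methods when all pairs are measured. That paper records the belief that, for $\Od$, the spectral threshold is also the information-theoretic one, and the first open direction it lists is the sparse networks met in practice. When the average degree is bounded, a positive fraction of the vertices is isolated, so one cannot recover every element. The basic questions become:
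\begin{center}
\emph{At exactly which noise level does a sparse network stop carrying information?}\\[2pt]
\emph{Does an efficient method reach that level?}
\end{center}

\subsection{Related works and our contribution}
Sharp guarantees for spectral methods, semidefinite relaxations and power iterations \cite{ZB18,L20,L22,GZ23} assume a growing degree and a growing signal-to-noise ratio. At constant signal-to-noise ratio on the complete graph, the limits of estimation are known for signs \cite{DAM17} and for angles \cite{PWBM16,YWF24}. For general compact groups there are a replica formula \cite{YWF24} and message passing algorithms \cite{PWBM18}. For $\Od$, Li \cite{Li26} gives evidence of computational hardness below the spectral threshold, conditional on the low-degree heuristic.

At bounded degree the natural candidate for the threshold is the Kesten--Stigum bound \cite{KS66} for broadcasting on trees. It is sharp for two states \cite{BRZ95,EKPS00}. This fact underlies the exact thresholds for two communities \cite{MNS15,M14} and for sign synchronization \cite{HLM12,LMX15,SKLZ15}. Beyond two states, sharpness is delicate. For the Potts model it fails with five or more states, and it holds at large degree with three or four \cite{Sly11,MSS23}. The three-state case at every degree was announced only recently \cite{O26}.

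Less is known for continuous spins. Pemantle and Steif \cite{PS99} located the robust phase transition of the Heisenberg model on trees, which is a different transition from reconstruction. Eldan, Mikulincer and Pieters \cite{EMP22} gave sufficient conditions for and against reconstruction for branching walks on spheres, with a separate analysis of the wrapped Gaussian kernel on the circle. The information-percolation bound \cite{PW18} applies to any graph, but it uses a contraction coefficient over all input laws, which in general exceeds the Kesten--Stigum coefficient. Grids are studied in \cite{AMM18}. We are not aware of an exact threshold at bounded degree, for any infinite group, under either Gaussian or Langevin noise.

We prove that the Kesten--Stigum bound is the exact threshold, critical point included, for $\SO(2)$ and $\SU(2)$ at every degree and for $\Od$ at degree $\Delta\ge C_0d^6$. We also prove that it is not the threshold for $\SO(3)$ or for permutations. The impossibility results are the main contribution. Bounding reconstruction by contraction of entropy is a known strategy \cite{KF09,GP23}. We show that it is lossless on spheres, by combining the inequalities of Weissler and Beckner \cite{W80,B92} with the infinite divisibility of the von Mises--Fisher law \cite{H76,K77}. For $\Od$ we use instead the redundancy between the branches of the tree. The algorithm is a matrix version of the self-avoiding walk estimators of \cite{M14,HS17}.

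\subsection{Organization}
Section~\ref{s:prelim} defines the model and the algorithm. Section~\ref{s:main} states the theorems and outlines their proofs, which occupy Section~\ref{s:proof}. The appendix lists the quoted results and proves an inequality for Haar measure.

\subsection{Notation}
We write $\lag A,B\rag=\tr(A^\top B)$, $\|A\|_F^2=\lag A,A\rag$, and $\Id$ for the identity. Integrals and norms $\|\cdot\|_p$ on $\GG$ refer to the Haar probability measure. For a probability density $f$ on $\GG$ we put
\[
m(f)=\int g f(g)\,dg,\qquad \KL(f)=\int f\log f .
\]
Convolution is $(f*f')(g)=\int f(gk^\top)f'(k)\,dk$, so that $m(f*f')=m(f)m(f')$. A \emph{linear} function on $\GG$ is one of the form $g\mapsto\lag A,g\rag$. We write $\MI$ for mutual information and $I_\alpha$ for the modified Bessel function. The letter $C$ denotes absolute constants that may change from line to line.

\section{Preliminaries}\label{s:prelim}
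Throughout, $\GG\neq\{\Id\}$ is a closed subgroup of $\Od$ that acts irreducibly on $\RR^d$. The labels $G_1,\dots,G_n$ are independent and Haar distributed. Each pair of vertices is an edge with probability $\Delta/n$, independently. On each edge $i<j$, with $g=G_iG_j^\top$, we observe $Y=Y_{ij}$ according to one of two models.
\begin{itemize}
\item Additive Gaussian noise, as in \cite{L20}:
\begin{equation}\label{GN}\tag{GN}
Y=g+\sigma W,\qquad W\in\RR^{d\times d}\text{ with i.i.d. standard normal entries.}
\end{equation}
\item Langevin noise, as in \cite{RCBL19}:
\begin{equation}\label{LN}\tag{LN}
Y=Ng,\qquad N\in\GG\text{ with density proportional to }e^{\theta\tr N},\quad\theta>0.
\end{equation}
\end{itemize}
The noise is independent across edges, and $Y_{ji}=Y_{ij}^\top$. All parameters are known and stay fixed as $n\to\infty$.

Put $H=Y/\sigma^2$ in \eqref{GN} and $H=\theta Y$ in \eqref{LN}. In both models the posterior density of $g$ given the single measurement $Y$ is
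\[
L(g)=e^{\lag H,g\rag}\Big/\int e^{\lag H,k\rag}dk .
\]
The \emph{Kesten--Stigum parameter} is
\begin{equation}\label{def:lambda}
\lambda=\Delta\eta,\qquad \eta=d^{-1}\,\E\|m(L)\|_F^2 .
\end{equation}
For $\SO(2)$ and $\SU(2)$, where $d=2$ and $d=4$, we have $\eta=\E[I_{d/2}(r)^2/I_{d/2-1}(r)^2]$. Here $r=d\theta$ under \eqref{LN}, and $r=\|d\sigma^{-2}e_1+\sqrt d\,\sigma^{-1}z\|$ with $z\sim\mathcal N(0,\Id)$ under \eqref{GN}.

Let $\pi_n$ be the posterior density of $G_1G_2^\top$ given the network and all the measurements. The optimal correlation is
\[
\rho_n=d^{-1}\,\E\|m(\pi_n)\|_F^2=1-\min_{\widehat X}\ d^{-1}\,\E\|\widehat X-G_1G_2^\top\|_F^2 .
\]
\emph{Weak recovery} is possible if $\liminf\rho_n>0$. We say that the data are \emph{uninformative} if $\E\|\pi_n-1\|_1\to0$. In that case $\rho_n\to0$, and no bounded function of $G_1G_2^\top$ can be estimated better than by a constant.

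Our estimator is a high power of the denoised data matrix, from which the walks that revisit a vertex are removed. Let $M_{ij}=m(L_{ij})$ if $ij$ is an edge, and $M_{ij}=0$ otherwise. For a path $\omega=(i_0,\dots,i_\ell)$ put $M_\omega=M_{i_0i_1}\cdots M_{i_{\ell-1}i_\ell}$.

\begin{algorithm}[h!]
\caption{Self-avoiding power method, for $\lambda>1$}\label{algo}
\begin{algorithmic}[1]
\State Set $\ell=\lceil2\log n/\log\lambda\rceil$, $p_\ell=(\ell+1)!/(\ell+1)^{\ell+1}$ and $K=\lceil n/p_\ell\rceil$.
\State Draw $K$ independent uniform colorings of the vertices with $\ell+1$ colors.
\State For each coloring and each $u\ne v$, sum $M_\omega$ over the paths of length $\ell$ from $u$ to $v$ whose vertices have distinct colors. Let $T_{uv}$ be the average of these sums over the colorings.
\State Output $\displaystyle\widehat X_{uv}=\Big(1-\frac1\lambda\Big)^2\frac{(n/\lambda)^\ell}{p_\ell\,(n-2)(n-3)\cdots(n-\ell)}\,T_{uv}$.
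\end{algorithmic}
\end{algorithm}

Step 3 is the color-coding dynamic program of \cite{AYZ95}, whose state is the pair of endpoints and the set of colors used. Since $p_\ell\ge e^{-\ell-1}$, the algorithm takes $n^{O(1+1/\log\lambda)}$ arithmetic operations, together with one integral over $\GG$ per edge. The matrices $\widehat X_{i1}$ estimate the $G_i$ up to the common factor $G_1^\top$.

\section{Main theorem}\label{s:main}
\subsection{Main results}
Theorems~\ref{thm:sphere}--\ref{thm:alg} hold under either \eqref{GN} or \eqref{LN}.

\begin{theorem}[Angles and quaternions]\label{thm:sphere}
Let $\GG=\SO(2)$ or $\SU(2)$, and let $\Delta>0$ be arbitrary. If $\lambda\le1$, the data are uninformative.
\end{theorem}

\begin{theorem}[Orthogonal groups]\label{thm:od}
There are absolute constants $C_0,C_1$ such that the following holds for $\GG=\Od$, every $d\ge1$ and every $\Delta\ge C_0d^6$. If $\lambda\le1$, the data are uninformative. If $\lambda>1$, then
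\[
\limsup_{n\to\infty}\rho_n\le C_1(1-1/\lambda)^2 .
\]
\end{theorem}

\begin{theorem}[Efficient recovery]\label{thm:alg}
For every $\GG$ and every $\Delta$, if $\lambda>1$ then Algorithm~\ref{algo} satisfies
\[
d^{-1}\,\E\|\widehat X_{uv}-G_uG_v^\top\|_F^2\le1-(1-1/\lambda)^2+o(1)\qquad\text{for all }u\neq v .
\]
\end{theorem}

In the settings of Theorems~\ref{thm:sphere} and~\ref{thm:od}, weak recovery is therefore possible if and only if $\lambda>1$, and it is then possible in polynomial time. For $\Od$ the transition is continuous, and the optimal correlation is of order $(1-1/\lambda)^2$ with constants that do not depend on $d$. The next theorem shows that such statements cannot hold for all groups.

\begin{theorem}[Rotations and permutations]\label{thm:gap}
Let $\GG$ be $\SO(3)$, or the group of permutations of $k\ge4$ coordinates acting on the vectors with sum zero. Consider \eqref{GN}. There is $\lambda_0<1$ such that, for every sufficiently large $\Delta$, weak recovery is possible at a noise level with $\lambda\le\lambda_0$.
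\end{theorem}

The proof of Theorem~\ref{thm:sphere} applies to spheres of all dimensions. In the spin $\mathrm O(q)$ model on a rooted tree $T$, the spin at the root is uniform on $S^{q-1}$. Given the spin $y$ of its parent, each other spin $z$ has density proportional to $e^{r\,y\cdot z}$. The cases $q=2$ and $q=3$ are the XY and Heisenberg models. Let $\br(T)$ be the branching number of $T$ \cite{Ly90}.

\begin{theorem}[Spin models on trees]\label{thm:tree}
Let $T$ be infinite and locally finite, let $q\ge2$ and $r>0$, and put $a_1=I_{q/2}(r)/I_{q/2-1}(r)$. The mutual information between the root spin and the spins at depth $t$ tends to $0$ if $\br(T)a_1^2<1$. It stays bounded away from $0$ if $\br(T)a_1^2>1$.
\end{theorem}

\subsection{The sketch of proof: redundancy between branches}
The network is locally a Poisson tree. Let $\mu$ be the posterior of the root given the labels at infinite depth, and let $\nu=L*\mu$ be the message sent along one edge. Write $\II(f)=\E\KL(f)$. Splitting the children of the root into two random halves gives
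\[
\II(\mu)\le\Delta\,\II(\nu)-\text{(information shared by the two halves)}.
\]
On spheres we prove $\II(\nu)\le\eta\,\II(\mu)$. For $\lambda\le1$ the two halves then share no information, which forces $\mu=1$.

For $\Od$ we follow $x=d^{-1}\E\|m(\mu)\|_F^2$. A sharp sub-Gaussian inequality for Haar measure gives $\II(\mu)\ge d^2x/2$. The same inequality shows that the shared information is at least a constant times $d^2x^2$. In the other direction we prove $\Delta\II(\nu)\le\lambda d^2x/2+Cd^8x^2/\Delta$. The difficulty is that this error must be quadratic in $x$, since any linear error would move the threshold. We obtain it from the fact that $\mu$ is a product of many weak messages, so that $\mu-1$ is a linear function up to terms of second order.

\section{Proofs}\label{s:proof}
\subsection{Reduction to a tree}
Call a random density on $\GG$ \emph{invariant} if its law is unchanged by left and right translations. In both models $(kgk',kYk')$ has the same law as $(g,Y)$ for all $k,k'\in\GG$. Hence $L$ is invariant.

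\begin{lemma}\label{lem:iso}
Let $f$ be the posterior density of a Haar element $g$ given some observation, and suppose that $f$ is invariant. Put $m=m(f)$ and $x=d^{-1}\E\|m\|_F^2$. Then
\[
\E[m\mid g]=xg,\qquad \E[mm^\top\mid g]=\E[m^\top m\mid g]=x\Id .
\]
\end{lemma}
\begin{proof}
The symmetric matrices $\E mm^\top$ and $\E m^\top m$ commute with $\GG$. By irreducibility they equal $x\Id$. If $Q$ is the law of $f$, then the law of $f$ given $g$ is $f(g)Q(df)$. By right invariance, the conditional law of $mg^\top$ does not depend on $g$. So $\E[mg^\top\mid g]=\E mg^\top=\E mm^\top$ and $\E[mm^\top\mid g]=\E mm^\top$. Left invariance handles $m^\top m$.
\end{proof}

Consider the same labels and measurements on a Galton--Watson tree with Poisson$(\Delta)$ offspring. For $t\ge1$, let $\mu_t$ be the posterior density of the root label given the tree, all measurements, and the labels at depth at least $t$. If $g'$ is the label of a child of the root and $g$ is the root label, then $gg'^\top$ and $g'$ are independent. Bayes' rule therefore gives
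\[
\mu_{t+1}\propto\prod_j L_j*\mu_{t,j},
\]
where $j$ runs over the children and $\mu_{t,j}$ is the posterior computed in the subtree of $j$.

The conditioning decreases with $t$. By reverse martingale convergence, $\mu_t$ and each $\mu_{t,j}$ converge weakly almost surely. Since $L_j$ is continuous and positive, the recursion upgrades this to uniform convergence. The limit $\mu$ is the posterior given the tail $\sigma$-field. It is continuous and positive, and
\begin{equation}\label{eq:fix}
\mu\propto\prod_j\nu_j,\qquad \nu_j=L_j*\mu_j .
\end{equation}
Each message $\nu_j$ is the posterior of the root label given the tail $\sigma$-field of one branch. It has the law $Q$ of $\nu=L*\mu$ with $L$ and $\mu$ \emph{independent}. The branches are independent given the root label $g_0$. Hence, given $g_0$, the messages form a Poisson process with intensity $\Delta\,\nu(g_0)Q(d\nu)$.

Multiplying all labels on the right by $k$ preserves the model. So does multiplying the root label and the measurements at the root on the left by $k$. Thus $\mu_t$, $\mu$ and $\nu$ are invariant. We put
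\[
x=d^{-1}\,\E\|m(\mu)\|_F^2,\qquad\text{so that}\qquad d^{-1}\,\E\|m(\nu)\|_F^2=\eta x
\]
by Lemma~\ref{lem:iso}.

\begin{lemma}\label{lem:local}
We have $\limsup\rho_n\le x^2$. If $\mu=1$ almost surely, the data are uninformative.
\end{lemma}
\begin{proof}
Fix $t$, and reveal every label at distance at least $t$ from both vertices $1$ and $2$. With probability $1-o(1)$, the depth-$t$ neighborhoods of $1$ and $2$ can be coupled to two independent Poisson trees. Then $G_1$ and $G_2$ are conditionally independent, and their posteriors $\mu_t,\mu_t'$ are independent copies of $\mu_t$. By Jensen's inequality and Lemma~\ref{lem:iso},
\[
\rho_n\le d^{-1}\E\|m(\mu_t)m(\mu_t')^\top\|_F^2+o(1)=\big(d^{-1}\E\|m(\mu_t)\|_F^2\big)^2+o(1).
\]
Convolution with a density contracts $L^1$, so also $\E\|\pi_n-1\|_1\le\E\|\mu_t-1\|_1+o(1)$. Let $t\to\infty$.
\end{proof}

\begin{lemma}[Splitting]\label{lem:split}
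Let $\mu',\mu''$ be independent copies of the posterior of the root given the messages of a Poisson$(\Delta/2)$ number of children. Let $f$ be the density of $g'g''^\top$, where $g'\sim\mu'$ and $g''\sim\mu''$ are drawn independently. Then
\[
\II(\mu)+\E\KL(f)\le\Delta\,\II(\nu)<\infty .
\]
\end{lemma}
\begin{proof}
Split the messages by fair coins into two collections $O'$ and $O''$. These are independent given $g_0$, so
\[
\II(\mu)=\MI(g_0;O',O'')=\MI(g_0;O')+\MI(g_0;O'')-\MI(O';O'').
\]
Mutual information is subadditive over conditionally independent observations. Each of the first two terms on the right is therefore at most $(\Delta/2)\II(\nu)$, and $\II(\nu)\le\II(L)<\infty$ by convexity.

The law of $(O',O'')$ has density $\int\mu'\mu''$ with respect to the product of its marginals. Since $f(k)=\int\mu'(kg)\mu''(g)\,dg$, this gives $\MI(O';O'')=\E[f(\Id)\log f(\Id)]$. By invariance of $\mu'$, the law of $f(k)$ does not depend on $k$. Hence $\MI(O';O'')=\E\KL(f)$.
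\end{proof}

\subsection{Proof of Theorems~\ref{thm:sphere} and~\ref{thm:tree}}
Let $K_r$ be the Markov operator on $S^{q-1}$ with kernel proportional to $e^{r\,y\cdot z}$. By the Funk--Hecke formula, it acts on spherical harmonics of degree $k$ as multiplication by
\[
a_k=I_{k+\alpha}(r)/I_\alpha(r),\qquad\alpha=q/2-1 .
\]

\begin{lemma}\label{lem:sdpi}
For $q\ge2$, $r>0$ and every continuous positive density $f$ on $S^{q-1}$,
\[
\KL(K_rf)\le a_1^2\,\KL(f).
\]
\end{lemma}
\begin{proof}
Tilt the law in Theorem~\ref{thm:hw} by $e^{-\alpha^2t/2}$. The result is again infinitely divisible, and its Laplace transform is $s\mapsto I_{\sqrt{2s+\alpha^2}}(r)/I_\alpha(r)$. At $s=k(k+2\alpha)/2$ this equals $a_k$. These values of $s$ are the eigenvalues of minus half the spherical Laplacian. Running spherical Brownian motion along the corresponding subordinator thus yields a symmetric Markov semigroup $P_t$ with eigenvalues $a_k^t$, and $P_1=K_r$.

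Put $c=-\log a_1$. Theorem~\ref{thm:amos} gives $a_k\le a_1^k$. Together with Theorem~\ref{thm:beckner}, this shows that for every density $f$, with harmonic expansion $\sqrt f=\sum_kF_k$,
\[
\lim_{s\downarrow0}s^{-1}\lag\sqrt f-P_s\sqrt f,\sqrt f\rag=\sum_k(-\log a_k)\|F_k\|_2^2\ge c\sum_kk\|F_k\|_2^2\ge\frac c2\KL(f).
\]
By uniform approximation we may assume that $f$ is a positive polynomial. Put $f_t=P_tf$. The symmetry of $P_s$ and the inequality $(y-z)(\log y-\log z)\ge4(\sqrt y-\sqrt z)^2$ give
\[
-\frac{d}{dt}\KL(f_t)=\lim_{s\downarrow0}\frac{\lag f_t-P_sf_t,\log f_t\rag}{s}\ge4\lim_{s\downarrow0}\frac{\lag\sqrt{f_t}-P_s\sqrt{f_t},\sqrt{f_t}\rag}{s}\ge2c\KL(f_t).
\]
Integrating over $0\le t\le1$ proves the lemma.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:sphere}}]
Identify $\GG$ with the unit complex numbers or the unit quaternions, that is, with $S^{d-1}$. The matrix of $g$ is linear in $g\in S^{d-1}$, so $\lag H,g\rag=r\,w\cdot g$ for some $r\ge0$ and $w\in S^{d-1}$. Multiplication is an isometry of the sphere. It follows that
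\[
(L*\mu)(g)=(K_r\mu)(w^{-1}g),\qquad d^{-1}\|m(L)\|_F^2=a_1^2 .
\]
Apply Lemma~\ref{lem:sdpi} for each $H$ and average. As $H$ is independent of $\mu$, we get $\II(\nu)\le\eta\,\II(\mu)$. For $\lambda\le1$, Lemma~\ref{lem:split} now forces $f=1$ almost surely.

Let $\phi$ be a nontrivial irreducible unitary representation of $\GG$, and put $A'=\int\phi\,\mu'$ and $A''=\int\phi\,\mu''$. Then $A'A''^*=\int\phi f=0$. Since $A'$ and $A''$ are i.i.d.,
\[
\|\E A'^*A'\|_F^2=\E\|A'A''^*\|_F^2=0 .
\]
So every nontrivial Fourier coefficient of $\mu'$ vanishes, and $\mu'=1$ almost surely. By \eqref{eq:fix}, $\mu$ is the normalized product of two densities distributed as $\mu'$. Hence $\mu=1$, and Lemma~\ref{lem:local} applies.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:tree}}]
Let $\mathcal C$ be a finite minimal cutset separating the root from infinity, and let $J<\infty$ be the mutual information between two adjacent spins. The information about a spin is subadditive over its branches. By Lemma~\ref{lem:sdpi} and reversibility, it contracts by the factor $a_1^2$ along each edge. By induction, the information between the root and $\mathcal C$ is at most $J\sum_{v\in\mathcal C}a_1^{2(|v|-1)}$. If $\br(T)a_1^2<1$, this sum can be made arbitrarily small, by the definition of the branching number. By data processing, the same bound holds for all sufficiently deep levels.

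The converse is the usual second moment argument \cite{EKPS00}. If $\br(T)a_1^2>1$, there is a unit flow $\varphi$ with $\sum_v\varphi(v)^2a_1^{-2|v|}<\infty$ \cite{Ly90}. Write $z_v$ for the spins and $o$ for the root, and put $S_t=a_1^{-t}\sum_{|v|=t}\varphi(v)z_v$. Then $\E[S_t\cdot z_o]=1$ and $\E\|S_t\|^2\le\sum_v\varphi(v)^2a_1^{-2|v|}$. So the posterior mean of $z_o$ stays away from $0$ in $L^2$, and Pinsker's inequality finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:od}}
In this subsection $\GG=\Od$. We use the following inequality, which is proved in the appendix.

\begin{lemma}\label{lem:subg}
For every $A\in\RR^{d\times d}$ and every density $f$ on $\Od$,
\[
\int e^{\lag A,g\rag}dg\le\exp\Big(\frac{\|A\|_F^2}{2d}\Big),\qquad\KL(f)\ge\frac d2\|m(f)\|_F^2 .
\]
\end{lemma}

For $\lambda>2$ the theorem holds with any $C_1\ge4$. For $\lambda<1$ we may increase $\Delta$ until $\lambda=1$, because additional edges only add information. So we assume $1\le\lambda\le2$. We write
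\[
\Gamma=\E[a^2+b^4],\qquad a=\inf_{\xi\text{ linear}}\|\mu-1-\xi\|_1,\qquad b=\|\mu-1\|_1,\qquad\eps=\frac{d^4}{\Delta}.
\]
Note that $a\le b\le2$, so $\Gamma\le20$. We will prove, for $C_0$ large,
\begin{align}
\Delta\,\II(\nu)&\ge\tfrac12d^2x+\tfrac1{18}d^2x^2,\label{eq:A}\\
\Delta\,\II(\nu)&\le\tfrac12\lambda d^2x+C\eps\Gamma,\label{eq:B}\\
\Gamma&\le Cd^4x^2.\label{eq:C}
\end{align}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:od}}]
By \eqref{eq:C}, the last term in \eqref{eq:B} is at most $Cd^8x^2/\Delta$. This is at most $d^2x^2/36$ when $C_0$ is large. Comparing with \eqref{eq:A} gives $x^2/36\le(\lambda-1)x/2$, that is, $x\le18(\lambda-1)$. If $\lambda=1$ then $x=0$, so $\Gamma=0$ and $\mu=1$. Both assertions follow from Lemma~\ref{lem:local}.
\end{proof}

\noindent{\bf Roadmap:} Lemma~\ref{lem:A} proves \eqref{eq:A}. Lemma~\ref{lem:msg} collects estimates for one message. Lemmas~\ref{lem:B} and~\ref{lem:C} deduce \eqref{eq:B} and \eqref{eq:C} from them.

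\begin{lemma}\label{lem:A}
Inequality \eqref{eq:A} holds.
\end{lemma}
\begin{proof}
Use the notation of Lemma~\ref{lem:split}, and put $x'=d^{-1}\E\|m(\mu')\|_F^2$. By Lemmas~\ref{lem:subg} and~\ref{lem:iso},
\[
\II(\mu)\ge\frac{d^2x}2,\qquad\E\KL(f)\ge\frac d2\,\E\|m(\mu')m(\mu'')^\top\|_F^2=\frac{d^2x'^2}2 .
\]
It remains to show that $x'\ge x/3$. We may assume $x>0$. Let $S$ be the sum of $m(\nu_j)$ over the first half of the children, and put $\gamma=\lambda x/2$. Lemma~\ref{lem:iso} and the Poisson structure give $\E[S\mid g_0]=\gamma g_0$ and $\E\|S\|_F^2=d(\gamma+\gamma^2)$. Thus $d\gamma=\E\lag S,g_0\rag=\E\lag S,m(\mu')\rag$. By the Cauchy--Schwarz inequality, $x'\ge\gamma/(1+\gamma)\ge x/(2+x)\ge x/3$.
\end{proof}

Let $\Pi$ be the orthogonal projection of $L^2(\GG)$ onto the complement of the constants and the linear functions. Put
\[
u=\nu-1,\qquad u_2=\Pi u,\qquad u_1=u-u_2,\qquad\tau=\|H\|_F/\sqrt d,\qquad\delta=d^2x+\eps\sqrt\Gamma .
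\]
Since $\int\lag A,g\rag^2dg=\|A\|_F^2/d$, we have $u_1(g)=d\lag m(\nu),g\rag$ and $\Delta\E\|u_1\|_2^2=\lambda d^2x$. Below, the exponent $p$ and the constant $c$ take only finitely many absolute values, and $C_0$ is chosen after them.

\begin{lemma}\label{lem:msg}
We have $\|\nu\|_p+\|1/\nu\|_p\le2e^{C\tau^2}$, and
\begin{equation}\label{eq:msg}
\Delta\E\|u_2\|_2^2\le C\eps\Gamma,\qquad
\Delta\E\big[e^{c\tau^2}\|u\|_p^4\big]\le C\eps\Gamma,\qquad
\Delta\E\big[e^{c\tau^2}\|u\|_p^2\big]\le C\delta .
\end{equation}
\end{lemma}
\begin{proof}
We first show that, for any absolute constant $c$,
\begin{equation}\label{eq:tau}
\Delta\E[\tau^2e^{c\tau^2}]\le Cd^2,\qquad\Delta\E[\tau^4e^{c\tau^2}]\le C\eps .
\end{equation}
Recall that $\eta\le2/\Delta$. Under \eqref{GN}, put $s=1/(d\sigma^2)$. The best linear estimator of $g$ from $Y$ gives $\eta\ge s/(1+s)$, so $s\le4/\Delta$. Then
\[
\tau^2\le2s^2d^2+2s\|W\|_F^2\le\frac{Cd^2}\Delta\Big(1+\frac{\|W\|_F^2}{d^2}\Big),
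\]
and \eqref{eq:tau} follows from $\E\exp(\|W\|_F^2/4d^2)\le\sqrt2$.

Under \eqref{LN} we have $\tau=\theta$ and $d\sqrt\eta=\E\tr N$, which increases with $\theta$. By the symmetry $g\mapsto-g$ and Lemma~\ref{lem:subg},
\[
\E\tr N=\frac{\int\tr g\,\sinh(\theta\tr g)\,dg}{\int e^{\theta\tr g}dg}\ge\theta e^{-\theta^2/2}.
\]
Hence $\theta<1$ and $\theta^2\le2ed^2/\Delta$, which again gives \eqref{eq:tau}.

Now put $\xi(g)=\lag H,g\rag$, $Z=\int e^\xi$ and $R=L-1-\xi$. Lemma~\ref{lem:subg} gives $\int e^{t\xi}\le e^{t^2\tau^2/2}$ for all real $t$. In particular $\|\xi\|_p\le C\tau$ and $1\le Z\le e^{\tau^2/2}$. Since $R=(e^\xi-1-\xi)-(Z-1)L$, we obtain
\[
\|L\|_p+\|1/L\|_p\le2e^{C\tau^2},\qquad\|R\|_p\le C\tau^2e^{C\tau^2},\qquad\|L-1\|_p\le C\tau e^{C\tau^2}.
\]
The first claim follows from Young's inequality, because $\nu=L*\mu$ and $1/\nu\le(1/L)*\mu$.

Next, $u=(L-1)*(\mu-1)=\xi*\mu+R*(\mu-1)$, and $(\xi*\mu)(g)=\lag Hm(\mu),g\rag$. A convolution in which one factor is linear is itself linear. So $u_2=\Pi\big(R*(\mu-1-\xi')\big)$ for every linear $\xi'$. Young's inequality yields
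\[
\|u_2\|_2\le\|R\|_2\,a,\qquad\|u\|_p\le\|L-1\|_p\,b,\qquad\|u\|_p\le C\frac{\|Hm(\mu)\|_F}{\sqrt d}+\|R\|_p\,b .
\]
Finally, $H$ and $\mu$ are independent, $\E[\|Hm(\mu)\|_F^2\mid H]=d\tau^2x$, and $\E b^2\le\sqrt\Gamma$. With \eqref{eq:tau}, the three bounds above give the three bounds in \eqref{eq:msg}.
\end{proof}

\begin{lemma}\label{lem:B}
Inequality \eqref{eq:B} holds.
\end{lemma}
\begin{proof}
Taylor's formula with integral remainder gives, for $u>-1$,
\begin{equation}\label{eq:taylor}
0\le(1+u)\log(1+u)-u-\frac{u^2}2+\frac{u^3}6\le\frac{u^4}3 .
\end{equation}
Since $-\Id\in\Od$, we have $\int u_1^3=0$. Lemma~\ref{lem:subg} gives $\|u_1\|_4\le C\|u_1\|_2\le C\|u\|_4$. Therefore
\[
\Big|\int u^3\Big|=\Big|\int u_2(u^2+uu_1+u_1^2)\Big|\le C\|u_2\|_2\|u\|_4^2 .
\]
As $\int u=0$, it follows that $\KL(\nu)\le\frac12\|u_1\|_2^2+C\big(\|u_2\|_2^2+\|u\|_4^4\big)$. Take expectations and use \eqref{eq:msg}.
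\end{proof}

\begin{lemma}\label{lem:C}
Inequality \eqref{eq:C} holds.
\end{lemma}
\begin{proof}
Since $\Gamma\le20$, we may assume $d^2x\le1$. Then $\delta\le C$. Put
\[
v=\log\nu-\int\log\nu,\qquad h=\sum_jv_j,\qquad D=\int(e^h-1-h)=\int e^h-1,
\]
where $v_j$ is formed from $\nu_j$. By \eqref{eq:fix}, $\mu=e^h/(1+D)$.

\emph{Step 1: reduction to $h$.} We have $\|\mu-e^h\|_1=D$, so $\|\mu-1-h\|_1\le2D$ and $a\le2D+\|\Pi h\|_2$. Pinsker's inequality gives $b^2\le-2\int\log\mu=2\log(1+D)\le2D$. Since $0\le e^h-1-h\le\frac12h^2e^{|h|}$, we conclude that
\begin{equation}\label{eq:Gh}
\Gamma\le3\,\E\int h^4(e^{2h}+e^{-2h})+2\,\E\|\Pi h\|_2^2 .
\end{equation}

\emph{Step 2: one summand.} We use the elementary bounds
\[
|\log\nu|\le|u|(1+1/\nu),\qquad0\le u-\log\nu\le u^2/\nu,\qquad1\le e^{-\int\log\nu}\le\int1/\nu .
\]
With the first claim of Lemma~\ref{lem:msg}, they give
\begin{equation}\label{eq:v}
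\|v\|_p\le Ce^{C\tau^2}\|u\|_{2p},\qquad\|e^{\pm2v}\|_p\le Ce^{C\tau^2},\qquad\|\log\nu-u\|_2\le Ce^{C\tau^2}\|u\|_8^2 .
\end{equation}
Fix $g_0,g\in\GG$ and $t\in\{0,2,-2\}$. With $\nu\sim Q$, define
\[
c_0=\Delta\E\big[\nu(g_0)(e^{tv(g)}-1)\big],\qquad c_i=\Delta\E\big[\nu(g_0)\,v(g)^ie^{tv(g)}\big]\quad(1\le i\le4).
\]
By invariance of $\nu$, in any such expectation we may replace $(g_0,g)$ by $(kg_0,kg)$, integrate over $k$, and apply H\"older's inequality in $k$. Using \eqref{eq:v} and \eqref{eq:msg}, this gives
\[
c_2\le C\delta,\qquad c_4\le C\eps\Gamma,\qquad|c_3|\le\tfrac12(c_2+c_4).
\]
Invariance also gives $\E v(g)=\E\int v=0$. Hence
\[
c_1=\Delta\E\big[v(g)u(g_0)e^{tv(g)}\big]+\Delta\E\big[v(g)(e^{tv(g)}-1)\big].
\]
Since $|e^{tv}-1|\le2|v|(1+e^{tv})$, both terms are quadratic, and the same argument yields $|c_1|\le C\delta$. Finally,
\[
c_0=t\,c_1|_{t=0}+\Delta\E\big[\nu(g_0)(e^{tv(g)}-1-tv(g))\big],
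\]
and $|e^{tv}-1-tv|\le2v^2(1+e^{tv})$. So $|c_0|\le C\delta$ as well.

\emph{Step 3: the Poisson sum.} Given the root label $g_0$, the variable $h(g)$ is compound Poisson. After tilting by $e^{th(g)}$, its first four cumulants are $c_1,\dots,c_4$. Thus
\[
\E[h(g)^4e^{th(g)}\mid g_0]=e^{c_0}\big(c_4+4c_3c_1+3c_2^2+6c_2c_1^2+c_1^4\big)\le C(\delta^2+\eps\Gamma).
\]
Regard $c_1|_{t=0}$ as a function of $g$. The second moment formula for Poisson sums gives
\[
\E[\|\Pi h\|_2^2\mid g_0]=\Delta\E\big[\nu(g_0)\|\Pi v\|_2^2\big]+\big\|\Pi c_1|_{t=0}\big\|_2^2\le\Delta\E\|\Pi v\|_2^2+C\delta^2 .
\]
Here the factor $\nu(g_0)$ averages to $1$, because $\|\Pi v\|_2$ is unchanged by translations. Moreover $\Pi v=u_2+\Pi(\log\nu-u)$, so $\Delta\E\|\Pi v\|_2^2\le C\eps\Gamma$ by \eqref{eq:v} and \eqref{eq:msg}.

Inserting these bounds in \eqref{eq:Gh} gives $\Gamma\le C(\delta^2+\eps\Gamma)\le C(d^4x^2+\eps\Gamma)$. Since $\eps\le1/C_0$, the last term is absorbed into the left side.
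\end{proof}

\subsection{Proof of Theorem~\ref{thm:alg}}
Condition on the labels and replace $M_{ij}$ by $G_i^\top M_{ij}G_j$. This replaces $\widehat X_{uv}$ by $G_u^\top\widehat X_{uv}G_v$, and the target by $\Id$. The new matrices are independent for distinct pairs. By Lemma~\ref{lem:iso},
\begin{equation}\label{eq:M}
\E M_{ij}=\E M_{ij}M_{ij}^\top=\E M_{ij}^\top M_{ij}=(\lambda/n)\Id .
\end{equation}
Let $\Omega$ be the set of self-avoiding paths of length $\ell$ from $u$ to $v$ in the complete graph. Then $|\Omega|=(n-2)\cdots(n-\ell)=(1-o(1))n^{\ell-1}$, and $\widehat X_{uv}=(1-1/\lambda)^2S$ with
\[
S=\frac{(n/\lambda)^\ell}{|\Omega|}\sum_{\omega\in\Omega}\zeta_\omega M_\omega .
\]
Here $p_\ell\zeta_\omega$ is the fraction of the colorings in which $\omega$ has distinct colors. The $\zeta_\omega$ are independent of the data, with $\E\zeta_\omega=1$ and $0\le\E\zeta_\omega\zeta_{\omega'}\le1+1/(Kp_\ell)\le1+1/n$. By \eqref{eq:M}, $\E S=\Id$.

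Suppose that $\omega$ and $\omega'$ share $k=k(\omega,\omega')$ edges. Integrating out the other edges produces the scalar $(\lambda/n)^{2(\ell-k)}$. What remains of each path is a product of the $k$ shared matrices, in some order and with some transposes. By \eqref{eq:M}, any such product has mean squared Frobenius norm $d(\lambda/n)^k$. The Cauchy--Schwarz inequality therefore gives
\[
|\E\lag M_\omega,M_{\omega'}\rag|\le d(\lambda/n)^{2\ell-k}.
\]

Fix $\omega$ and let $\omega'\ne\omega$. The shared edges form maximal runs along $\omega'$. There is an initial run of length $k'\ge0$, a final run of length $k''\ge0$, and there are $r\ge0$ interior runs of lengths $k_1,\dots,k_r\ge1$. The initial and final runs coincide with those of $\omega$. Given its length, an interior run is determined by its position in $\omega'$, its first vertex in $\omega$ and its direction, which leaves at most $2\ell^2$ choices. The number of vertices of $\omega'$ that remain to be chosen is $\ell-1-k-r$. Hence
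\[
\sum_{\omega'\ne\omega}\Big(\frac n\lambda\Big)^{k(\omega,\omega')}\le n^{\ell-1}\sum_{k',k''\ge0}\lambda^{-k'-k''}\sum_{r\ge0}\Big(\frac{2\ell^2}{n(\lambda-1)}\Big)^r=\frac{(1+o(1))\,n^{\ell-1}}{(1-1/\lambda)^2}.
\]
The term $\omega'=\omega$ adds $(n/\lambda)^\ell\le n^{\ell-2}$. So $d^{-1}\E\|S\|_F^2\le(1-1/\lambda)^{-2}+o(1)$. Together with $\E S=\Id$, this gives
\[
d^{-1}\E\|(1-1/\lambda)^2S-\Id\|_F^2\le1-(1-1/\lambda)^2+o(1).\eqno\qed
\]

\subsection{Proof of Theorem~\ref{thm:gap}}
Here constants may depend on $\GG$. Put $\chi(g)=\tr g$. For the groups in the theorem we have $d\ge3$, $\int\chi=0$ and $\int\chi^2=\int\chi^3=1$. In particular
\begin{equation}\label{eq:cubic}
d\int\chi^3>2 .
\end{equation}
This is a matrix form of the third-moment criterion for a discontinuous transition in \cite{LKZ17}. We combine it with an interpolation in the manner of \cite{KXZ16}.

\emph{Step 1: one site.} Let $\psi(\gamma)$ be the relative entropy of $\sqrt{\gamma d}\,g+W$ with respect to $W$, where $g$ is Haar distributed. Write the likelihood ratio as $1+U$, and put $\beta=\gamma d$. For independent Haar elements $g_1,g_2,g_3$, let $y_{ij}=e^{\beta\chi(g_i^\top g_j)}-1$. Gaussian integration gives
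\[
\E U^2=\E y_{12}=\frac{\beta^2}2+\frac{\beta^3}6\int\chi^3+O(\beta^4),\qquad
\E U^3=3(\E y_{12})^2+\E y_{12}y_{23}y_{31}=\frac{\beta^3}d+O(\beta^4).
\]
The last step uses $\chi*\chi=\chi/d$. By the lower bound in \eqref{eq:taylor},
\[
\psi(\gamma)\ge\frac{d^2\gamma^2}4+\frac{d^2\gamma^3}{12}\Big(d\int\chi^3-2\Big)-O(\gamma^4).
\]
By \eqref{eq:cubic} and continuity, we can fix $q>0$ and $\lambda_*<1$ with
\[
c_*:=\psi(\lambda_*q)-\lambda_*d^2q^2/4>0 .
\]
Choose $\sigma$ so that $\Delta/(d\sigma^2)=\lambda_*$. As $\Delta\to\infty$ we have $L(g)=1+\lag H,g\rag+O(\|H\|_F^2e^{C\|H\|_F})$, and so $m(L)=H/d$ up to an error of the same order. Hence $\lambda\to\lambda_*$, and any $\lambda_0\in(\lambda_*,1)$ will do.

\emph{Step 2: interpolation.} Consider edge probability $t\Delta/n$, with $0\le t\le1$, together with side observations $\sqrt{\gamma d}\,G_i+W_i$. Let $\Psi(t,\gamma)$ be $1/n$ times the relative entropy of these data with respect to the following null law: the network is the same, the measurements are independent with their marginal law, and the side observations are pure noise. Then $\Psi(0,\gamma)=\psi(\gamma)$.

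In this model put $\bar x=d^{-1}\E\|\E[G_1\mid\text{data}]\|_F^2$ and $\bar\rho=d^{-1}\E\|\E[G_1G_2^\top\mid\text{data}]\|_F^2$. The I-MMSE identity \cite{GSV05} gives $\partial_\gamma\Psi=d^2\bar x/2$.

Adding the edge $12$ increases the relative entropy by $\E[Z\log Z]$. Here $Z=\int L\pi$, where $\pi$ is the posterior of $G_1G_2^\top$ without that edge and $L$ is independent of $\pi$. We have $\E Z=1$, and the expansion of $L$ gives
\[
\E[Z\log Z]=\frac{\E\|m(\pi)\|_F^2}{2\sigma^2}+O(\sigma^{-3}).
\]
The edge $12$ is present with probability at most $\Delta/n$, so $\E\|m(\pi)\|_F^2=d\bar\rho+o(1)$. Summing over all pairs,
\[
\partial_t\Psi=\lambda_*d^2\bar\rho/4+O(\Delta^{-1/2})+o(1),
\]
uniformly in $t$ and $\gamma$. If $(G_i')$ is a sample from the posterior, then
\[
\bar\rho+\frac1n\ge\frac1d\,\E\Big\|\frac1n\sum_iG_i^\top G_i'\Big\|_F^2\ge\Big(\frac1{nd}\sum_i\E\lag G_i,G_i'\rag\Big)^2=\bar x^2 .
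\]
Differentiate $\Psi$ along the path $\gamma=(1-t)\lambda_*q$, and use $\bar x^2-2q\bar x\ge-q^2$. This gives $\Psi(1,0)\ge c_*-O(\Delta^{-1/2})-o(1)$.

Along the path $\gamma=0$ we have $\bar\rho\le\rho_n$, so $\Psi(1,0)\le\lambda_*d^2\rho_n/4+O(\Delta^{-1/2})+o(1)$. For large $\Delta$, the two bounds imply $\liminf\rho_n>0$.\qed

\section{Conclusion}
On sparse random networks, an efficient power method reaches the exact limit of weak recovery for angles and quaternions at every degree, and for $\Od$ at large bounded degree. For $\SO(3)$ and for permutations, the limit lies strictly below the Kesten--Stigum bound at large degree.

Three questions remain open. We have not determined the threshold for $\Od$ with $d\ge2$ when $\Delta<C_0d^6$, and we do not expect the exponent $6$ to be optimal. Above the threshold we have found the optimal correlation for $\Od$ only up to a constant factor; its exact value would follow from uniqueness of the informative solution of \eqref{eq:fix}, together with a local refinement of the estimator. Finally, the estimator behind Theorem~\ref{thm:gap} is the posterior mean, and we know of no efficient method in that regime.

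\section*{Appendix: important technical ingredients}
\setcounter{section}{1}
\renewcommand{\thesection}{\Alph{section}}
\setcounter{theorem}{0}
\setcounter{equation}{0}

\begin{theorem}[Hartman \cite{H76}, Kent \cite{K77}]\label{thm:hw}
For $r>0$, the function $s\mapsto I_{\sqrt{2s}}(r)/I_0(r)$ is the Laplace transform of an infinitely divisible probability law on $[0,\infty)$.
\end{theorem}

\begin{theorem}[Tur\'an inequality, see \cite{A74}]\label{thm:amos}
For $r>0$ and $\alpha\ge0$, we have $I_{\alpha+2}(r)/I_{\alpha+1}(r)\le I_{\alpha+1}(r)/I_\alpha(r)$.
\end{theorem}

\begin{theorem}[Weissler \cite{W80} for $q=2$, Beckner \cite{B92}]\label{thm:beckner}
Let $q\ge2$. Let $F=\sum_kF_k$ be the expansion in spherical harmonics of a function on $S^{q-1}$ with $\int F^2=1$, where the sphere carries the uniform probability measure. Then $\int F^2\log F^2\le2\sum_kk\|F_k\|_2^2$.
\end{theorem}

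\begin{theorem}[Pr\'ekopa \cite{P73}]\label{thm:prekopa}
If $w(t,y)$ is log-concave in $(t,y)$, then $\int w(t,y)\,dt$ is log-concave in $y$.
\end{theorem}

The proof of Lemma~\ref{lem:subg} rests on a duality between moments of a determinant and a Laguerre integral. Identities of this kind go back to Kaneko \cite{K93}; see \cite{F25} for a survey. We verify the one we need directly.

\begin{proof}[{\bf Proof of Lemma~\ref{lem:subg}}]
Fix an integer $p\ge1$, and let $W$ be a standard Gaussian $d\times d$ matrix. The polynomial $\Phi(M)=\E\det(M+W)^{2p}$ is invariant under left and right multiplication by $\Od$. So it equals a symmetric polynomial $P(y)$ in the squared singular values $y_1,\dots,y_d$ of $M$. Define a second symmetric polynomial by
\[
J(y)=\int_{(0,\infty)^p}w(t,y)\,dt,\qquad w(t,y)=\prod_{k<l}(t_k-t_l)^4\prod_{k=1}^p\Big(e^{-t_k}\prod_{i=1}^d(t_k+y_i)\Big).
\]

\emph{Step 1: both $P$ and $J$ solve the system}
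\begin{equation}\label{eq:pde}
2y_i\partial_i^2F+(1+y_i)\partial_iF+\sum_{j\ne i}\frac{y_i\partial_iF-y_j\partial_jF}{y_i-y_j}=pF,\qquad1\le i\le d .
\end{equation}
The function $\det^{2p}$ is homogeneous of degree $2p$ in the $i$th column. Euler's identity and Gaussian integration by parts give
\[
\sum_j\big(M_{ji}\partial_{M_{ji}}+\partial_{M_{ji}}^2\big)\Phi=2p\Phi .
\]
Evaluate this at a diagonal $M$ with distinct $y_i$. The term $j=i$ equals $2y_i\partial_iP+2\partial_iP+4y_i\partial_i^2P$. For $j\ne i$, setting $M_{ji}=z$ adds $z^2$ to $y_i+y_j$ and preserves $y_iy_j$. Hence $\partial^2_{M_{ji}}\Phi=2(y_i\partial_iP-y_j\partial_jP)/(y_i-y_j)$, and $P$ solves \eqref{eq:pde}.

For $J$, take $y$ with distinct positive entries and put $r_{ik}=1/(t_k+y_i)$. Then
\[
0=\sum_k\int\partial_{t_k}(t_kr_{ik}w)\,dt=\int w\sum_k\Big(r_{ik}-t_kr_{ik}+\sum_{j\ne i}t_kr_{ik}r_{jk}+4\sum_{l\ne k}\frac{t_kr_{ik}}{t_k-t_l}\Big)dt .
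\]
Substitute the identities
\[
t_kr_{ik}=1-y_ir_{ik},\qquad t_kr_{ik}r_{jk}=\frac{y_ir_{ik}-y_jr_{jk}}{y_i-y_j},\qquad\sum_{k\ne l}\frac{t_kr_{ik}}{t_k-t_l}=\frac{y_i}2\sum_{k\ne l}r_{ik}r_{il}.
\]
Since $\partial_iw=w\sum_kr_{ik}$ and $\partial_i^2w=w\sum_{k\ne l}r_{ik}r_{il}$, we obtain \eqref{eq:pde} for $J$.

\emph{Step 2: $P/P(0)=J/J(0)$.} Otherwise let $F$ be the nonzero homogeneous part of lowest degree of the difference. Its degree is positive, and it solves \eqref{eq:pde} with the terms $y_i\partial_iF$ and $pF$ removed. Let $c\,y^\kappa$ be its lexicographically leading term, with $\kappa_1\ge\dots\ge\kappa_d$, and let $i$ be the last index with $\kappa_i>0$. We compute the coefficient of $y^\kappa/y_i$ in the $i$th equation.

The first two terms contribute $c\,\kappa_i(2\kappa_i-1)$. For $a>b$, the $j$th divided difference sends $y_i^ay_j^b+y_i^by_j^a$ to $(a-b)\sum y_i^{a'}y_j^{b'}$, where the sum is over $a'+b'=a+b-1$ with $b\le a',b'\le a-1$. It annihilates $y_i^ay_j^a$. A contribution from $j<i$ would need $a>\kappa_j$, which contradicts the maximality of $\kappa$. A contribution from $j>i$ needs $b=0$ and $a=\kappa_i$, and equals $c\,\kappa_i$. The total is a positive multiple of $c$, which is a contradiction.

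\emph{Step 3: log-concavity.} By symmetry, $J$ is $p!$ times the integral of $w$ over the convex set $0<t_1<\dots<t_p$. There $w$ is jointly log-concave in $t$ and $y\in[0,\infty)^d$. By Theorem~\ref{thm:prekopa}, $\log P$ is concave on $[0,\infty)^d$. At $y=0$, symmetry and \eqref{eq:pde} give $\partial_i\log P(0)=p/d$. A concave function lies below its tangent plane, so
\begin{equation}\label{eq:det}
\Phi(M)/\Phi(0)\le\exp(p\|M\|_F^2/d).
\end{equation}

\emph{Step 4: the limit $p\to\infty$.} Shifting the Gaussian variable gives
\[
\Phi(M)=e^{-\|M\|_F^2/2}\,\E\big[\det(W)^{2p}e^{\lag M,W\rag}\big].
\]
Under the Gaussian law reweighted by $\det(W)^{2p}$, write $W=gB$ in polar form. Then $g$ is Haar distributed and independent of $B$, and $B^2$ is a Wishart matrix with $d+2p$ degrees of freedom. In particular $B/\sqrt{2p}\to\Id$ in probability. With $M=A/\sqrt{2p}$, inequality \eqref{eq:det} reads
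\[
e^{-\|A\|_F^2/(4p)}\;\E\int e^{\lag AB/\sqrt{2p},\,g\rag}dg\le\exp\big(\|A\|_F^2/(2d)\big).
\]
Fatou's lemma gives the first assertion. The second follows from the variational inequality $\KL(f)\ge\lag A,m(f)\rag-\log\int e^{\lag A,g\rag}dg$ with $A=d\,m(f)$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AMM18} E.~Abbe, L.~Massouli\'e, A.~Montanari, A.~Sly, and N.~Srivastava. Group synchronization on grids. \emph{Math. Stat. Learn.}, 1:227--256, 2018.
\bibitem{AYZ95} N.~Alon, R.~Yuster, and U.~Zwick. Color-coding. \emph{J. ACM}, 42, 1995.
\bibitem{A74} D.~E. Amos. Computation of modified Bessel functions and their ratios. \emph{Math. Comp.}, 28, 1974.
\bibitem{B92} W.~Beckner. Sobolev inequalities, the Poisson semigroup, and analysis on the sphere $S^n$. \emph{Proc. Natl. Acad. Sci. USA}, 89:4816--4819, 1992.
\bibitem{BRZ95} P.~M. Bleher, J.~Ruiz, and V.~A. Zagrebnov. On the purity of the limiting Gibbs state for the Ising model on the Bethe lattice. \emph{J. Stat. Phys.}, 79, 1995.
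\bibitem{DAM17} Y.~Deshpande, E.~Abbe, and A.~Montanari. Asymptotic mutual information for the balanced binary stochastic block model. \emph{Inf. Inference}, 6, 2017.
\bibitem{EMP22} R.~Eldan, D.~Mikulincer, and H.~Pieters. Community detection and percolation of information in a geometric setting. \emph{Combin. Probab. Comput.}, 31, 2022.
\bibitem{EKPS00} W.~Evans, C.~Kenyon, Y.~Peres, and L.~J. Schulman. Broadcasting on trees and the Ising model. \emph{Ann. Appl. Probab.}, 10, 2000.
\bibitem{F25} P.~J. Forrester. Dualities in random matrix theory. arXiv:2501.07144, 2025.
\bibitem{GZ23} C.~Gao and A.~Y. Zhang. Optimal orthogonal group synchronization and rotation group synchronization. \emph{Inf. Inference}, 12, 2023.
\bibitem{GP23} Y.~Gu and Y.~Polyanskiy. Non-linear log-Sobolev inequalities for the Potts semigroup and applications to reconstruction problems. \emph{Comm. Math. Phys.}, 404, 2023.
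\bibitem{GSV05} D.~Guo, S.~Shamai, and S.~Verd\'u. Mutual information and minimum mean-square error in Gaussian channels. \emph{IEEE Trans. Inform. Theory}, 51, 2005.
\bibitem{H76} P.~Hartman. Completely monotone families of solutions of $n$-th order linear differential equations and infinitely divisible distributions. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 3, 1976.
\bibitem{HLM12} S.~Heimlicher, M.~Lelarge, and L.~Massouli\'e. Community detection in the labelled stochastic block model. arXiv:1209.2910, 2012.
\bibitem{HS17} S.~B. Hopkins and D.~Steurer. Efficient Bayesian estimation from few samples: community detection and related problems. In \emph{FOCS}, 2017.
\bibitem{K93} J.~Kaneko. Selberg integrals and hypergeometric functions associated with Jack polynomials. \emph{SIAM J. Math. Anal.}, 24, 1993.
\bibitem{K77} J.~T. Kent. The infinite divisibility of the von Mises--Fisher distribution for all values of the parameter in all dimensions. \emph{Proc. London Math. Soc. (3)}, 35, 1977.
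\bibitem{KS66} H.~Kesten and B.~P. Stigum. Additional limit theorems for indecomposable multidimensional Galton--Watson processes. \emph{Ann. Math. Statist.}, 37, 1966.
\bibitem{KXZ16} F.~Krzakala, J.~Xu, and L.~Zdeborov\'a. Mutual information in rank-one matrix estimation. In \emph{IEEE Information Theory Workshop}, 2016.
\bibitem{KF09} C.~K\"ulske and M.~Formentin. A symmetric entropy bound on the non-reconstruction regime of Markov chains on Galton--Watson trees. \emph{Electron. Commun. Probab.}, 14, 2009.
\bibitem{LMX15} M.~Lelarge, L.~Massouli\'e, and J.~Xu. Reconstruction in the labelled stochastic block model. \emph{IEEE Trans. Netw. Sci. Eng.}, 2, 2015.
\bibitem{LKZ17} T.~Lesieur, F.~Krzakala, and L.~Zdeborov\'a. Constrained low-rank matrix estimation: phase transitions, approximate message passing and applications. \emph{J. Stat. Mech.}, 2017.
\bibitem{Li26} Z.~Li. Algorithmic contiguity from low-degree heuristic II: predicting detection-recovery gaps. arXiv:2604.17410, 2026.
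\bibitem{L20} S.~Ling. Near-optimal performance bounds for orthogonal and permutation group synchronization via spectral methods. arXiv:2008.05341, 2020.
\bibitem{L22} S.~Ling. Improved performance guarantees for orthogonal group synchronization via generalized power method. \emph{SIAM J. Optim.}, 32, 2022.
\bibitem{Ly90} R.~Lyons. Random walks and percolation on trees. \emph{Ann. Probab.}, 18, 1990.
\bibitem{M14} L.~Massouli\'e. Community detection thresholds and the weak Ramanujan property. In \emph{STOC}, 2014.
\bibitem{MNS15} E.~Mossel, J.~Neeman, and A.~Sly. Reconstruction and estimation in the planted partition model. \emph{Probab. Theory Related Fields}, 162, 2015.
\bibitem{MSS23} E.~Mossel, A.~Sly, and Y.~Sohn. Exact phase transitions for stochastic block models and reconstruction on trees. In \emph{STOC}, 2023.
\bibitem{O26} OpenAI. The exact reconstruction threshold for the three-state symmetric channel. Preprint, github.com/openai/math, 2026.
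\bibitem{PS99} R.~Pemantle and J.~E. Steif. Robust phase transitions for Heisenberg and other models on general trees. \emph{Ann. Probab.}, 27, 1999.
\bibitem{PWBM16} A.~Perry, A.~S. Wein, A.~S. Bandeira, and A.~Moitra. Optimality and sub-optimality of PCA for spiked random matrices and synchronization. arXiv:1609.05573, 2016.
\bibitem{PWBM18} A.~Perry, A.~S. Wein, A.~S. Bandeira, and A.~Moitra. Message-passing algorithms for synchronization problems over compact groups. \emph{Comm. Pure Appl. Math.}, 71:2275--2322, 2018.
\bibitem{PW18} Y.~Polyanskiy and Y.~Wu. Application of information-percolation method to reconstruction problems on graphs. arXiv:1806.04195, 2018.
\bibitem{P73} A.~Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)}, 34, 1973.
\bibitem{RCBL19} D.~M. Rosen, L.~Carlone, A.~S. Bandeira, and J.~J. Leonard. SE-Sync: a certifiably correct algorithm for synchronization over the special Euclidean group. \emph{Int. J. Robot. Res.}, 38:95--125, 2019.
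\bibitem{SKLZ15} A.~Saade, F.~Krzakala, M.~Lelarge, and L.~Zdeborov\'a. Spectral detection in the censored block model. In \emph{ISIT}, 2015.
\bibitem{S11} A.~Singer. Angular synchronization by eigenvectors and semidefinite programming. \emph{Appl. Comput. Harmon. Anal.}, 30:20--36, 2011.
\bibitem{Sly11} A.~Sly. Reconstruction for the Potts model. \emph{Ann. Probab.}, 39, 2011.
\bibitem{W80} F.~B. Weissler. Logarithmic Sobolev inequalities and hypercontractive estimates on the circle. \emph{J. Funct. Anal.}, 37, 1980.
\bibitem{YWF24} K.~Y. Yang, T.~L.~H. Wee, and Z.~Fan. Asymptotic mutual information in quadratic estimation problems over compact groups. arXiv:2404.10169, 2024.
\bibitem{ZB18} Y.~Zhong and N.~Boumal. Near-optimal bounds for phase synchronization. \emph{SIAM J. Optim.}, 28:989--1016, 2018.
\end{thebibliography}
\end{document}
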